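\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{parskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}

\begin{document}

\title{Delayed Reseeding Gives an Approximate Majority of\\
Approximate Degree $n^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An \textit{approximate majority} is a Boolean function on $n$ bits that equals $0$ when at most a quarter of the bits are ones and equals $1$ when at least three quarters are. Srinivasan asked for the least approximate degree of such a function. The standard bounds are $\Omega(\sqrt n)$ and $O(n)$. We show that the answer is $n^{1/2+o(1)}$, and that the same holds for quantum query complexity. More generally, we determine both quantities up to a factor $n^{o(1)}$ for every position and width of the gap. The upper bounds come from a \textit{pseudo-deterministic} quantum counting algorithm: with $\sqrt{n/\eps}\cdot n^{o(1)}$ queries, it returns with high probability one fixed $(1+\eps)$-approximation to the Hamming weight of its input. The main idea is a recursive rounding scheme in which each intermediate result selects fresh rounding grids for later blocks, but only at much finer scales.
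\end{abstract}

\section{Introduction}

Deciding whether most bits of a string are ones is easy when the vote is lopsided and hard when it is close. A few random samples distinguish strings with at most $n/4$ ones from strings with at least $3n/4$ ones, whereas exact majority requires $\Omega(n)$ queries even on a quantum computer. The sampling algorithm pays for its speed by being indecisive: on some intermediate inputs, its answer is essentially a coin flip. Suppose we let the algorithm choose its answers on the intermediate inputs, but require it to commit to one answer for each of them. It must then compute a total Boolean function, called an \textit{approximate majority}. How much does this commitment cost?

For polynomials, this question was posed by Srinivasan, and it appears in O'Donnell's 2012 collection of open problems \cite{OD12}. It asks for the least degree of a function
\begin{equation}\label{eq:problem}
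    p:\{-1,1\}^n\to[-1,-\tfrac23]\cup[\tfrac23,1]
    \quad\text{with}\quad
    \begin{cases}
        p(z)\geq \tfrac23 & \text{if } \sum_i z_i\geq n/2,\\
        p(z)\leq -\tfrac23 & \text{if } \sum_i z_i\leq -n/2.
    \end{cases}
\end{equation}
One reason for interest in the question is that some approximate majorities have polynomial-size circuits of constant depth \cite{Ajt83}. A linear lower bound for \eqref{eq:problem} would therefore give a linear lower bound on the approximate degree of $\mathrm{AC}^0$; see \cite{BT22} for background. In this paper, we show that the least degree is $n^{1/2+o(1)}$.

\paragraph{Related Work.}
A minimum-weight input accepted by an approximate majority is sensitive to more than $n/4$ coordinates. The work of Nisan and Szegedy \cite{NS94} thus gives a lower bound of $\Omega(\sqrt n)$. By Paturi's theorem \cite{Pat92}, every \textit{symmetric} approximate majority has approximate degree $\Theta(n)$. We are not aware of an earlier $o(n)$ upper bound for any approximate majority.

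An algorithm that returns the same valid answer with high probability on each input is called pseudo-deterministic \cite{GG11}. Goldreich, Goldwasser and Ron \cite{GGR13} showed that classical algorithms of this kind need $\Omega(n)$ queries to estimate the Hamming weight. The quantum version of the model is studied in \cite{AGL26}. Without the requirement of a fixed answer, the quantum query complexity of approximate counting is well understood \cite{BHMT02,NW99}.

Our construction uses three existing ideas. Rounding to a randomly shifted grid makes an estimate reproducible with good probability, as in the work of Saks and Zhou \cite{SZ99}. Letting the grid for one coordinate depend on other coordinates can greatly reduce the number of possible roundings of an approximately known vector; this goes back to Lebesgue's brick tilings, and related rounding schemes appear in \cite{HK18,VDPRV22}. Finally, a string from a short known list can be identified by repeated quantum searches for the first disagreement with a guess \cite{Kot14,LL16}. Our lower bound uses spectral sensitivity \cite{ABKRT21} and the classical commutation relation for the up and down operators of the Boolean lattice \cite{Pro82}.

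\paragraph{Contributions.}
We construct a function that approximates the Hamming weight within a factor $1+\eps$ on every input and has quantum query complexity $\sqrt{n/\eps}\cdot n^{o(1)}$. Thresholding it determines the exponent in Srinivasan's problem. We also prove a lower bound for every total function that separates weights at most $a$ from weights at least $b$, and we show that it is attained up to a factor $n^{o(1)}$ for all $a<b$. The new ingredient in the construction is a delay in the dependence of the grids on earlier results. This delay allows the brick idea to be applied recursively, with only a constant factor of precision lost at each level.

\section{Setup}

For $x\in\{0,1\}^n$, let $|x|$ be the number of ones in $x$. We write $\log$ for the logarithm to base $2$, and all implied constants are absolute.

\begin{definition}[Gap Threshold]
    For integers $0\leq a<b\leq n$, an \emph{$(a,b)$-threshold} is a total function $f:\{0,1\}^n\to\{0,1\}$ with $f(x)=0$ whenever $|x|\leq a$ and $f(x)=1$ whenever $|x|\geq b$.
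\end{definition}

An approximate majority is an $(\lfloor n/4\rfloor,\lceil 3n/4\rceil)$-threshold.

\paragraph{Complexity Measures.}
The \textit{approximate degree} $\adeg(f)$ is the least degree of a real polynomial within $1/3$ of $f$ at every point of $\{0,1\}^n$. The \textit{spectral sensitivity} $\lambda(f)$ is the operator norm of the adjacency matrix of the graph formed by the hypercube edges $\{x,y\}$ with $f(x)\neq f(y)$. For a function $V$ on $\{0,1\}^n$, not necessarily Boolean, $Q(V)$ is the least worst-case number of queries made by a quantum algorithm that outputs $V(x)$ with probability at least $2/3$ for every $x$. Computation between queries is unrestricted.

We use the following published results.

\begin{fact}[\cite{BBCMW01}]\label{f:poly}
    The acceptance probability of a quantum algorithm making $T$ queries is a polynomial of degree at most $2T$ in the input. In particular, $\adeg(f)\leq 2Q(f)$.
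\end{fact}

\begin{fact}[\cite{ABKRT21}]\label{f:lambda}
    Every total Boolean function satisfies $\lambda(f)=O(\adeg(f))$.
\end{fact}

\begin{fact}[\cite{BHMT02}]\label{f:count}
    Given a string of length $s$ and unknown weight $w$, and an integer $M\geq1$, a quantum algorithm making $O(M)$ queries outputs $\tilde w\in[0,s]$ such that, with probability at least $8/\pi^2$,
    \[
        |\tilde w-w|\leq 2\pi\sqrt{ws}/M+\pi^2s/M^2 .
    \]
\end{fact}

\begin{fact}[\cite{DH96}]\label{f:first}
    With $O(\sqrt m)$ queries and success probability at least $2/3$, a quantum algorithm can find the first one in an $m$-bit string or report that there is none.
\end{fact}

\paragraph{Shifted Rounding.}
The \textit{grid} of width $\delta>0$ and shift $\tau\in[0,1)$ is $\{e^{\delta(k+\tau)}:k\in\mathbb Z\}$. For $y>0$, let $R_{\delta,\tau}(y)$ be the least grid point that is at least $y$, and let $R_{\delta,\tau}(0)=0$. The \textit{label} of the grid point $e^{\delta(k+\tau)}$ is the bit $k \bmod 2$, and the label of $0$ is $0$.

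\section{Pseudo-Deterministic Counting by Delayed Reseeding}
\label{sec:main}

We first describe the design informally. Split the input into $m$ blocks, recursively compute a rounded weight for each block, add the results, and round the sum. Cheap estimates of the block weights leave at most two possibilities for each rounded weight. With fixed grids, however, every block can be close to a rounding boundary at once. There are then $2^m$ possible sequences of results, and finding the right one takes about $m$ recursive calls.

Suppose instead that the grids used for a block depend on the results for the earlier blocks. An input can still be close to every boundary along one sequence of results, but any departure from that sequence leads to unrelated grids, for which most blocks are easy. If only $K$ sequences remain possible, then quantum search finds the right one with about $\sqrt m\log K$ calls. This is the saving we want at every level of the recursion.

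The difficulty is that one uncertain result can now change all later results. The sum becomes less predictable, and restoring predictability with a much coarser grid loses too much accuracy over many levels. Our remedy is to let a result reseed only the grids that lie at least $D$ levels further down. These grids are so fine that changing them rarely affects a later block's result when the grids above them are random. On the other hand, fresh fine grids make a block predictable however the grids above them were chosen.

We now give the construction. Fix $n\geq16$ and $0<\eps\leq1$, and set
\begin{equation}\label{eq:params}
    r=\big\lceil(\log n\cdot\log\log n)^{1/4}\big\rceil,\qquad
    m=2^r,\qquad J=\Big\lceil\frac{\log n}{r}\Big\rceil,\qquad D=r .
\end{equation}
Thus $D\geq2$ and $4\leq m\leq n$. Pad the input with zeros to length $N=m^J\leq mn$, and place its bits at the leaves of a complete ordered $m$-ary tree. Leaves have level $0$ and the root has level $J$. Let $w_u$ be the number of ones in the subtree of a node $u$. The grid width at level $j$ is
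\[
    \delta_j=\tfrac{\eps}{4}\,16^{\,j-J},\qquad 0\leq j\leq J .
\]

\begin{definition}[Calls and Keys]\label{def:calls}
    Let $\Sigma$ be the set of bit strings of length less than $m$. A \emph{call} of level $j$ is a tuple $\alpha=(\sigma_J,\dots,\sigma_{j+1})\in\Sigma^{J-j}$. Its \emph{node} is reached from the root by moving, at each level $\ell>j$, to child number $\mathrm{length}(\sigma_\ell)+1$. For $j\geq1$, the \emph{key} of $\alpha$ is the pair
    \[
        \big(\text{node of }\alpha,\ (\sigma_\ell)_{j+D\leq \ell\leq J}\big),
    \]
    and $\alpha\sigma$ denotes the call of level $j-1$ obtained by appending $\sigma_j=\sigma$.
\end{definition}

The string $\sigma_\ell$ records the labels returned by the earlier children of the ancestor at level $\ell$. The key discards the most recent of these records, which creates the delay.

Assign a shift in $[0,1)$ to every key. For a call $\alpha$ of level $j\geq1$, let $R_\alpha$ be rounding with width $\delta_j$ and the shift of its key. Labels of values of $\alpha$ always refer to this grid. We define the value $V_\alpha(x)$ recursively. At level $0$, both the value and its label are the input bit at the node. At level $j\geq1$, start with the empty string $\sigma$. For $c=1,\dots,m$, set $y_c=V_{\alpha\sigma}(x)$ and then append the label of $y_c$ to $\sigma$. Finally, set
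\begin{equation}\label{eq:value}
    V_\alpha(x)=R_\alpha(y_1+\dots+y_m).
\end{equation}
We call $(y_1,\dots,y_m)$ the \textit{run} of $\alpha$ on $x$. Our estimator $V(x)$ is the value of the root call, which is the empty tuple. Once the shifts are fixed, $V$ is a deterministic function of $x$.

\subsection{Theoretical Results and Discussion}

Write $\Phi(n)=\exp\big(C(\log n\cdot\log\log n)^{3/4}\big)=n^{o(1)}$, where $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:count}
    For every $n\geq16$ and $0<\eps\leq1$, the shifts can be chosen so that $|x|\leq V(x)\leq(1+\eps)|x|$ for all $x\in\{0,1\}^n$ and
    \[
        Q(V)\leq \Phi(n)\sqrt{n/\eps}.
    \]
\end{theorem}

\begin{theorem}\label{thm:gap}
    Let $n\geq16$ and $0\leq a<b\leq n$, and put
    \[
        \Gamma=\frac{\max\{(a+1)(n-a),\ b(n-b+1)\}}{b-a}.
    \]
    Every $(a,b)$-threshold $f$ satisfies $\lambda(f)\geq\sqrt\Gamma$, and some $(a,b)$-threshold $f$ satisfies $Q(f)=O(\Phi(n)\sqrt\Gamma)$. Hence the least approximate degree and the least quantum query complexity of an $(a,b)$-threshold both lie between $\Omega(\sqrt\Gamma)$ and $O(\Phi(n)\sqrt\Gamma)$.
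\end{theorem}

For example, a gap of width $g\leq n/2$ centered at $n/2$ has complexity $n^{1+o(1)}/\sqrt g$. The case $g=n/2$ is Srinivasan's problem.

\begin{corollary}\label{cor:main}
    The least degree of a function satisfying \eqref{eq:problem} lies between $\Omega(\sqrt n)$ and $O(\Phi(n)\sqrt n)$. In particular, it is $n^{1/2+o(1)}$.
\end{corollary}

Theorem~\ref{thm:count} is proved in Appendix~\ref{ap:count}, and the other two statements in Appendix~\ref{ap:gap}.

\medskip\noindent
{\bf Discussion.}
Theorem~\ref{thm:count} is optimal up to the factor $\Phi(n)$ for all $1/n\leq\eps\leq1$. Indeed, for $a=\lceil 1/(2\eps)\rceil-1$, any $(1+\eps)$-approximation decides whether $|x|>a$, and this $(a,a+1)$-threshold has $\Gamma\geq n/(4\eps)$. This argument also applies to algorithms whose output varies between executions. So for quantum counting with relative error, pseudo-determinism raises the worst-case query complexity by at most a factor $n^{o(1)}$.

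Corollary~\ref{cor:main} also rules out one route to a linear lower bound on the approximate degree of $\mathrm{AC}^0$. An argument that uses only the defining property of approximate majorities cannot give an exponent above $1/2$. Particular approximate majorities may of course have larger degree, as majority itself does.

\section{Conclusion}

We have shown that the least approximate degree of an approximate majority is $n^{1/2+o(1)}$, and we have found the corresponding answer for every gap. Our upper and lower bounds still differ by the factor $\Phi(n)$, and we do not know whether it can be made polylogarithmic or constant. The shifts are chosen by the probabilistic method, and we bound only the number of queries. It would be interesting to achieve the same exponent with a time-efficient algorithm, or with a monotone function.

\begin{thebibliography}{99}

\bibitem{AGL26} H.~Aaronson, T.~Gur, and J.~Li. Pseudo-deterministic quantum algorithms. Preprint, 2026.

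\bibitem{ABKRT21} S.~Aaronson, S.~Ben-David, R.~Kothari, S.~Rao, and A.~Tal. Degree vs.\ approximate degree and quantum implications of Huang's sensitivity theorem. In \emph{STOC}, 2021.

\bibitem{Ajt83} M.~Ajtai. $\Sigma^1_1$-formulae on finite structures. \emph{Annals of Pure and Applied Logic}, 24, 1983.

\bibitem{BBCMW01} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf. Quantum lower bounds by polynomials. \emph{Journal of the ACM}, 48, 2001.

\bibitem{BHMT02} G.~Brassard, P.~H{\o}yer, M.~Mosca, and A.~Tapp. Quantum amplitude amplification and estimation. \emph{Contemporary Mathematics}, 305, 2002.

\bibitem{BT22} M.~Bun and J.~Thaler. Approximate degree in classical and quantum computing. \emph{Foundations and Trends in Theoretical Computer Science}, 15, 2022.

\bibitem{DH96} C.~D\"urr and P.~H{\o}yer. A quantum algorithm for finding the minimum. arXiv:quant-ph/9607014, 1996.

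\bibitem{GG11} E.~Gat and S.~Goldwasser. Probabilistic search algorithms with unique answers and their cryptographic applications. ECCC TR11-136, 2011.

\bibitem{GGR13} O.~Goldreich, S.~Goldwasser, and D.~Ron. On the possibilities and limitations of pseudodeterministic algorithms. In \emph{ITCS}, 2013.

\bibitem{HK18} W.~Hoza and A.~Klivans. Preserving randomness for adaptive algorithms. In \emph{RANDOM}, 2018.

\bibitem{Kot14} R.~Kothari. An optimal quantum algorithm for the oracle identification problem. In \emph{STACS}, 2014.

\bibitem{LL16} C.~Y.-Y.~Lin and H.-H.~Lin. Upper bounds on quantum query complexity inspired by the Elitzur--Vaidman bomb tester. \emph{Theory of Computing}, 12, 2016.

\bibitem{NW99} A.~Nayak and F.~Wu. The quantum query complexity of approximating the median and related statistics. In \emph{STOC}, 1999.

\bibitem{NS94} N.~Nisan and M.~Szegedy. On the degree of Boolean functions as real polynomials. \emph{Computational Complexity}, 4, 1994.

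\bibitem{OD12} R.~O'Donnell. Open problems in analysis of Boolean functions. arXiv:1204.6447, 2012.

\bibitem{Pat92} R.~Paturi. On the degree of polynomials that approximate symmetric Boolean functions. In \emph{STOC}, 1992.

\bibitem{Pro82} R.~Proctor. Representations of $\mathfrak{sl}(2,\mathbb C)$ on posets and the Sperner property. \emph{SIAM Journal on Algebraic and Discrete Methods}, 3, 1982.

\bibitem{SZ99} M.~Saks and S.~Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{Journal of Computer and System Sciences}, 58, 1999.

\bibitem{VDPRV22} J.~Vander Woude, P.~Dixon, A.~Pavan, J.~Radcliffe, and N.~V.~Vinodchandran. Geometry of rounding. Preprint, 2022.

\end{thebibliography}

\appendix

\section{Analysis of the Estimator}\label{ap:count}

We begin with the elementary properties of rounding.

\begin{lemma}\label{lem:round}
    Let $R=R_{\delta,\tau}$.
    \begin{enumerate}
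        \item[(a)] $R$ is nondecreasing, and $y\leq R(y)\leq e^\delta y$ for all $y\geq0$.
        \item[(b)] On an interval $[y,e^\delta y]$, the function $R$ takes at most two values. If it takes two, then their labels differ.
        \item[(c)] If $\tau$ is uniform on $[0,1)$, then $\E R(y)=\kappa(\delta)y$, where $\kappa(\delta)=(e^\delta-1)/\delta\leq e^\delta$.
        \item[(d)] If $\tau$ is uniform and $0<y\leq y'$, then $\Pr(R(y)\neq R(y'))\leq (y'-y)/(\delta y)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Parts (a) and (b) hold because consecutive grid points have ratio $e^\delta$ and opposite labels. For $y>0$ and uniform $\tau$, the variable $\ln(R(y)/y)$ is uniform on $[0,\delta)$, which gives (c). The event in (d) is $\{R(y)<y'\}$, so its probability is at most $\ln(y'/y)/\delta\leq(y'-y)/(\delta y)$.
\end{proof}

Since $\sum_{i\leq j}\delta_i\leq2\delta_j$, part (a) and induction show that every call $\alpha$ of level $j$ with node $v$ satisfies
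\begin{equation}\label{eq:accuracy}
    w_v\leq V_\alpha(x)\leq e^{2\delta_j}w_v .
\end{equation}
At the root, $e^{2\delta_J}=e^{\eps/2}\leq1+\eps$. The accuracy claim in Theorem~\ref{thm:count} therefore holds for every choice of shifts.

\subsection{Candidate Runs}

Set
\[
    L=Dr+2D .
\]
Calls of level at most $L$ will be evaluated by reading their whole subtree. Here we fix a call $\alpha$ of level $j>L$ with node $v$, and put $q=j-L\geq1$.

A \textit{profile} for $\alpha$ assigns an integer $t_u\in\{0,\dots,N\}$ to each of the $m^L$ descendants $u$ of $v$ at level $q$. For these nodes, put $\hw_u=e^{-\delta_{q-1}/2}\,t_u$. For higher nodes in the subtree of $v$, define $\hw_u$ by summing over children. The profile is \textit{valid} for $x$ if
\[
    \hw_u\leq w_u\leq e^{\delta_{q-1}}\hw_u
    \qquad\text{for every descendant $u$ of $v$ at level $q$.}
\]

Fix a profile. For each call $\beta$ extending $\alpha$ (including $\alpha$ itself), with level $i\geq q$ and node $u$, we define a set $Y(\beta)$ of candidate sums and a set $S(\beta)=R_\beta(Y(\beta))$ of candidate values.
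\begin{itemize}
    \item If $i=q$, then $Y(\beta)=[\hw_u,\ e^{3\delta_{q-1}}\hw_u]$.
    \item If $i>q$, a \textit{candidate run} of $\beta$ is a sequence $(y_1,\dots,y_m)$ such that $y_c\in S(\beta\sigma)$ for every $c$, where $\sigma$ is the string of labels of $y_1,\dots,y_{c-1}$. Then $Y(\beta)$ is the set of sums of candidate runs.
\end{itemize}
These sets are nonempty. They depend on the profile and on the shifts at nodes in the subtree of $u$, and they can be computed without querying $x$.

\begin{lemma}\label{lem:cand}
    For every such call $\beta$, the following hold.
    \begin{enumerate}
        \item[(a)] $Y(\beta)\subseteq[\hw_u,\ e^{3\delta_{i-1}}\hw_u]$ and $S(\beta)\subseteq[\hw_u,\ e^{2\delta_i}\hw_u]$.
        \item[(b)] $S(\beta)$ consists of one value, or of two values with different labels.
        \item[(c)] If the profile is valid for $x$, then $V_\beta(x)\in S(\beta)$. If in addition $i>q$, then the run of $\beta$ on $x$ is a candidate run.
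    \end{enumerate}
\end{lemma}

\begin{proof}
    The first inclusion in (a) holds at level $q$ by definition. At any level it implies the second, because $3\delta_{i-1}+\delta_i\leq2\delta_i$. Summing the second inclusion over children gives the first at the next level. Part (b) follows from Lemma~\ref{lem:round}(b), as $3\delta_{i-1}\leq\delta_i$.

    For (c) at level $q$, equation \eqref{eq:accuracy} places the sum of the run in $[w_u,e^{2\delta_{q-1}}w_u]$, which is contained in $Y(\beta)$ by validity. At higher levels, induction shows that each entry of the run is a candidate value of the corresponding call.
\end{proof}

By (b), a candidate run is determined by its string of labels. We say that $\beta$ is \textit{ambiguous} if $|S(\beta)|=2$.

\subsection{Bounding the Number of Candidate Runs}

Keep $\alpha$ and the profile fixed, and let the shifts of all keys be independent and uniform on $[0,1)$. The next lemma shows that ambiguity becomes exponentially unlikely as we move up from level $q$.

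\begin{lemma}\label{lem:contract}
    For $q+D-1\leq i\leq j$, each call of level $i$ extending $\alpha$ is ambiguous with probability at most $2^{-(i-q-D+1)}$.
\end{lemma}

\begin{proof}
    Let $p_i$ be the largest of these probabilities at level $i$. It suffices to prove that $p_i\leq p_{i-1}/2$ for $i\geq q+D$. Consider a call $\beta$ of level $i$, with node $u$ and children $u_1,\dots,u_m$. We may assume that $\hw_u>0$, since otherwise $S(\beta)=\{0\}$.

    \textit{The first ambiguous child.}
    Construct a candidate run of $\beta$ from left to right. There is only one choice at each step until an ambiguous call is reached. Let $F_c$ be the event that this first happens at child $c$. If no $F_c$ occurs, then $\beta$ is not ambiguous. The shifts in the subtrees of $u_1,\dots,u_{c-1}$ determine whether the construction reaches child $c$ without ambiguity, and which call it makes there. Ambiguity of that call depends only on shifts in the subtree of $u_c$. Thus $F_c$ depends only on shifts in the first $c$ subtrees, and
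    \begin{equation}\label{eq:first}
        \Pr(F_c)\leq p_{i-1}.
    \end{equation}

    \textit{The later children.}
    Put $s=i-D+1$, so that $q<s\leq i-1$. Let $z$ be a descendant of $u$ whose level lies between $s$ and $i-1$. A key at $z$ involves only strings $\sigma_\ell$ with $\ell\geq s+D=i+1$, and these strings are part of $\beta$. Therefore all calls at $z$ that extend $\beta$ share one rounding map, which we denote by $R_z$. Define
    \[
        \lo_z=R_z(\hw_z),\qquad \hi_z=R_z\big(e^{3\delta_{s-1}}\hw_z\big)
    \]
    when $z$ has level $s$, and at higher levels define
    \[
        \lo_z=R_z\Big(\sum_{z'\text{ child of }z}\lo_{z'}\Big),\qquad
        \hi_z=R_z\Big(\sum_{z'\text{ child of }z}\hi_{z'}\Big).
    \]
    By Lemma~\ref{lem:cand}(a) and monotonicity, $S(\gamma)\subseteq[\lo_z,\hi_z]$ simultaneously for all calls $\gamma$ at $z$ that extend $\beta$. The shift of $R_z$ is independent of the shifts below $z$. Applying Lemma~\ref{lem:round}(c) once per level gives
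    \begin{equation}\label{eq:envelope}
        \E[\hi_{u_c}-\lo_{u_c}]
        =\Big(\prod_{\ell=s}^{i-1}\kappa(\delta_\ell)\Big)\big(e^{3\delta_{i-D}}-1\big)\hw_{u_c}
        \leq 8\delta_{i-D}\hw_{u_c}.
    \end{equation}
    Here the product is at most $e^{1/2}\leq2$, and $e^{3\delta}-1\leq4\delta$ for $\delta\leq1/64$.

    \textit{The final rounding.}
    On $F_c$, all candidate runs agree in their first $c-1$ entries. By Lemma~\ref{lem:cand}(a), their $c$-th entries differ by at most $(e^{2\delta_{i-1}}-1)\hw_{u_c}\leq3\delta_{i-1}\hw_{u_c}$. Hence $Y(\beta)$ has diameter at most
    \[
        \Delta_c=3\delta_{i-1}\hw_{u_c}+\sum_{c'>c}\big(\hi_{u_{c'}}-\lo_{u_{c'}}\big).
    \]
    The variable $\Delta_c$ depends only on shifts in the last $m-c$ subtrees, so it is independent of $F_c$. The shift of $R_\beta$ is independent of all shifts below $u$, and $\min Y(\beta)\geq\hw_u$. Combining Lemma~\ref{lem:round}(d) with \eqref{eq:first} and \eqref{eq:envelope}, we obtain
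    \begin{align*}
        \Pr(\beta\text{ is ambiguous})
        &\leq\sum_{c=1}^m\frac{\Pr(F_c)\,\E\Delta_c}{\delta_i\hw_u}
        \leq p_{i-1}\,\frac{3\delta_{i-1}+8m\,\delta_{i-D}}{\delta_i}\\
        &= p_{i-1}\Big(\frac{3}{16}+\frac{8m}{16^D}\Big)
        \leq\frac{p_{i-1}}{2}.
    \end{align*}
    The last step uses $16^D=m^4$ and $m\geq4$.
\end{proof}

The preceding proof used that the coarse grids are shared between histories. The next one uses that the fine grids are not.

\begin{lemma}\label{lem:tail}
    For every $K>0$, the probability that $\alpha$ has at least $K$ candidate runs is at most $2e^{-K/8}$.
\end{lemma}

\begin{proof}
    Throughout the proof, condition on arbitrary values of all shifts at levels greater than $j-D$. Ambiguity at level $j-D$ does not depend on these shifts. By Lemma~\ref{lem:contract}, a call of that level extending $\alpha$ is ambiguous with probability at most
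    \[
        2^{-(L-2D+1)}\leq m^{-D}.
    \]
    The argument for \eqref{eq:first} remains valid under the conditioning. A union bound over $F_1,\dots,F_m$ shows that the largest conditional probability of ambiguity grows by a factor of at most $m$ per level. After $D-1$ levels, we find that
    \[
        \Pr(\alpha\sigma\text{ is ambiguous})\leq 1/m\qquad\text{for every }\sigma\in\Sigma .
    \]
    If a call extends $\alpha\sigma$ and has level at most $j-D$, then its key contains $\sigma_j=\sigma$. Distinct strings $\sigma$ therefore use disjoint sets of the unconditioned shifts. It follows that the labeled sets $S(\alpha\sigma)$, for $\sigma\in\Sigma$, are conditionally independent.

    Let $Z_c$ be the number of distinct prefixes of length $c$ among the label strings of candidate runs of $\alpha$. Then $Z_0=1$, and $Z_m$ is the number of candidate runs. A prefix $\sigma$ of length $c<m$ has exactly $|S(\alpha\sigma)|$ one-bit extensions that are prefixes. Let $\mathcal F_c$ be the $\sigma$-algebra generated by the labeled sets $S(\alpha\sigma)$ with $\sigma$ of length less than $c$. It determines the prefixes of length $c$. For $0\leq\theta\leq1$, independence gives
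    \[
        \E\big[(1+\theta)^{Z_{c+1}}\mid\mathcal F_c\big]
        \leq\big((1+\theta)(1+\theta/m)\big)^{Z_c}
        \leq\big(1+\theta(1+2/m)\big)^{Z_c}.
    \]
    Apply this $m$ times, starting with $\theta=e^{-2}$. The parameter never exceeds $e^{-2}(1+2/m)^m\leq1$, so $\E(1+e^{-2})^{Z_m}\leq2$. Since $\ln(1+e^{-2})>1/8$, Markov's inequality proves the bound conditionally, and hence unconditionally.
\end{proof}

\begin{lemma}\label{lem:good}
    There are a number $K=n^{O(1)}$ and a choice of shifts such that every call of level greater than $L$, with every profile, has at most $K$ candidate runs.
\end{lemma}

\begin{proof}
    We may assume that $J>L$, so that $m^L\leq N\leq n^2$. There are at most $2^{mJ}$ calls of positive level, and each call of level greater than $L$ has $(N+1)^{m^L}$ profiles. Take
    \[
        K=8\big(m^L\ln(N+1)+mJ+1\big).
    \]
    By Lemma~\ref{lem:tail} and a union bound, random shifts fail with probability at most $2/e<1$.
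\end{proof}

\subsection{The Query Algorithm}

Valid profiles can be obtained by ordinary quantum counting.

\begin{lemma}\label{lem:relative}
    Let $0<\eta\leq1$. Given a string of length $s$ and weight $w$, one can use $O(\sqrt{s/\eta})$ quantum queries to output an integer $t\in[0,s]$ that satisfies $e^{-\eta/2}w\leq t\leq e^{\eta/2}w$ with probability at least $8/\pi^2$.
\end{lemma}

\begin{proof}
    Apply Fact~\ref{f:count} with $M=\lceil130\sqrt{s/\eta}\,\rceil$, and let $t$ be an integer nearest to $\tilde w$. On success, $|\tilde w-w|\leq(\sqrt{\eta w}+\eta)/20$. If $\eta w\leq4$, this is less than $1/2$, so $t=w$. Otherwise,
    \[
        |t-w|\leq\tfrac12+\tfrac1{20}\big(\sqrt{\eta w}+\eta\big)
        \leq\big(\tfrac18+\tfrac{3}{80}\big)\eta w\leq\tfrac16\eta w .
    \]
    Finally, $e^{-\eta/2}\leq1-\eta/6$ and $1+\eta/6\leq e^{\eta/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
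    Fix shifts as in Lemma~\ref{lem:good}. Accuracy follows from \eqref{eq:accuracy}. Let $T_j$ be the maximum of $Q(V_\alpha)$ over all calls $\alpha$ of level $j$. Reading the subtree gives $T_j\leq m^j$, which we use for $j\leq L$. Now let $\alpha$ have level $j>L$, and put $q=j-L$.

    \textit{Obtaining a profile.}
    Apply Lemma~\ref{lem:relative} with $\eta=\delta_{q-1}\geq\eps16^{-J}/4$ to each of the $m^L$ subtrees at level $q$, taking the median of $O(\log n)$ repetitions. The resulting profile is valid with probability at least $9/10$. The number of queries is
    \[
        O\big(m^L\,4^J\sqrt{m^j/\eps}\,\log n\big).
    \]
    Compute the candidate runs of $\alpha$. There are at most $K$ of them. If the profile is valid, they include the true run by Lemma~\ref{lem:cand}(c).

    \textit{Identifying the run.}
    Maintain a prefix $\sigma$ of the true label string, initially empty. In each round, extend $\sigma$ to the label string $\pi$ of a candidate run, always choosing a next bit that is consistent with the largest number of candidate runs. Call a position $c$ \textit{marked} if the label of $V_{\alpha\pi_{<c}}(x)$ differs from $\pi_c$, where $\pi_{<c}=\pi_1\cdots\pi_{c-1}$. This is well defined whether or not $\pi_{<c}$ is a prefix of the true string, because every call has a value on every input. Find the first marked position using Fact~\ref{f:first}.

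    If no position is marked, then $\pi$ is the true label string. It determines the true run by Lemma~\ref{lem:cand}(b), and we output the value \eqref{eq:value}. If $c$ is the first marked position, then the true string begins with $\pi_{<c}$ followed by $1-\pi_c$, and we take this as the new $\sigma$. By the choice of $\pi_c$, the number of candidate runs consistent with $\sigma$ has fallen by a factor of at least two. So there are at most $1+\log K=O(\log n)$ rounds. The algorithm stops with an arbitrary answer if it exceeds this bound or if no candidate remains.

    Each marking test is implemented by a recursive algorithm of level $j-1$. We repeat it $O(\log n)$ times, take a majority vote coherently, and uncompute. This approximates the exact marking operation within $n^{-A}$ in norm, for any desired constant $A$. We also repeat each search $O(\log n)$ times and keep its most frequent answer. There are $O(\sqrt m\log^2n)$ marking tests in all, and their errors add. With suitable constants, this stage fails with probability at most $1/10$ on a valid profile, and it uses $O(\sqrt m\,(\log n)^3\,T_{j-1})$ queries.

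    \textit{Solving the recurrence.}
    The algorithm succeeds with probability at least $4/5$. Dividing its query count by $m^{j/2}$ gives, for $j>L$,
    \[
        \frac{T_j}{m^{j/2}}\leq O(\log^3n)\,\frac{T_{j-1}}{m^{(j-1)/2}}
        +O\big(\eps^{-1/2}m^L4^J\log n\big).
    \]
    For $j\leq L$, the left side is at most $m^L$. Since $m^J\leq mn$, we conclude that
    \[
        Q(V)=T_J\leq\sqrt{n/\eps}\cdot m^{L+1}(\log n)^{O(J)} .
    \]
    By \eqref{eq:params}, the logarithm of $m^{L+1}(\log n)^{O(J)}$ is $O(r^3+J\log\log n)=O\big((\log n\cdot\log\log n)^{3/4}\big)$.
\end{proof}

\section{Bounds for Gap Thresholds}\label{ap:gap}

For the lower bound, we follow the subgraph induced by $f^{-1}(1)$ from one layer of the cube to the next.

\begin{lemma}\label{lem:lower}
    Every $(a,b)$-threshold $f$ satisfies $\lambda(f)^2\geq(a+1)(n-a)/(b-a)$.
\end{lemma}

\begin{proof}
    Let $H_k$ have an orthonormal basis indexed by the strings of weight $k$, with $H_{n+1}=\{0\}$. Let $U_k:H_k\to H_{k+1}$ send each string to the sum of its neighbors of weight $k+1$. Two distinct strings of weight $k$ have equally many common upper and lower neighbors. Each string has $n-k$ upper neighbors and $k$ lower neighbors. Thus, for $1\leq k\leq n$,
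    \begin{equation}\label{eq:comm}
        U_k^*U_k=U_{k-1}U_{k-1}^*+(n-2k)I .
    \end{equation}
    The graph between consecutive layers is biregular, so $\|U_k\|^2=c_k$, where $c_k=(k+1)(n-k)$. Note that $c_k-c_{k-1}=n-2k$.

    Let $P_k$ be the projection of $H_k$ onto the strings accepted by $f$, and put
    \[
        A_k=P_{k+1}U_kP_k,\qquad B_k=P_{k+1}U_k(I-P_k).
    \]
    Apart from zero rows and columns, $B_k$ is a submatrix of the matrix defining $\lambda(f)$. Hence $\|B_k\|\leq\lambda(f)$. By \eqref{eq:comm},
    \[
        A_k^*A_k\preceq P_kU_k^*U_kP_k
        =A_{k-1}A_{k-1}^*+B_{k-1}B_{k-1}^*+(n-2k)P_k .
    \]
    If $P_k\neq0$, taking largest eigenvalues on the range of $P_k$ gives
    \begin{equation}\label{eq:step}
        \|A_k\|^2\leq\|A_{k-1}\|^2+\lambda(f)^2+c_k-c_{k-1}.
    \end{equation}

    Let $a'\leq n$ be the largest index with $P_{a'}=0$. Then $a\leq a'<b$, $A_{a'}=0$, and $A_b=U_b$. Summing \eqref{eq:step} over $a'<k\leq b$ yields $c_b\leq(b-a')\lambda(f)^2+c_b-c_{a'}$. Therefore
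    \[
        \lambda(f)^2\geq(a'+1)\Big(1+\frac{n-b}{b-a'}\Big)
        \geq(a+1)\Big(1+\frac{n-b}{b-a}\Big)=\frac{(a+1)(n-a)}{b-a}. \qedhere
    \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
    Complementing the input and the output turns an $(a,b)$-threshold into an $(n-b,n-a)$-threshold. This preserves $\lambda$ and $Q$, and it exchanges the two terms in the definition of $\Gamma$. Lemma~\ref{lem:lower} thus gives $\lambda(f)\geq\sqrt\Gamma$.

    For the upper bound, write $g=b-a$ and $k=n-b+1$. By the same symmetry, we may assume that $a+1\leq k$. We have $n=a+g+k-1$ and $\Gamma\geq kb/g\geq k$.

    Suppose first that $g\leq k$, so that $n\leq3k$. Apply Theorem~\ref{thm:count} with $\eps=g/(2b)$, and let $f(x)=\Ind(V(x)\geq b)$. Since $(1+\eps)a\leq a+g/2<b$, this is an $(a,b)$-threshold. It satisfies
    \[
        Q(f)\leq\Phi(n)\sqrt{6kb/g}\leq\Phi(n)\sqrt{6\Gamma}.
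    \]

    If $g>k$, ignore the last $g-k$ input bits. Any $(a,a+k)$-threshold on the remaining $n'=a+2k-1$ bits is an $(a,b)$-threshold on the original input. If $n'<16$, we read all of these bits. Otherwise, the first case provides such a function with query complexity at most $\Phi(n)\sqrt{6(a+k)}\leq\Phi(n)\sqrt{12\Gamma}$.

    The last sentence of the theorem follows from Facts~\ref{f:poly} and~\ref{f:lambda}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
    Substitute $z_i=2x_i-1$, and take $a=\lfloor n/4\rfloor$ and $b=\lceil3n/4\rceil$, so that $\Gamma=\Theta(n)$. If $p$ satisfies \eqref{eq:problem}, then $(1+p)/2$ is within $1/6$ of the $(a,b)$-threshold $\Ind(p>0)$. Theorem~\ref{thm:gap} gives $\deg p=\Omega(\sqrt n)$.

    Conversely, take the function $f$ from the upper bound in Theorem~\ref{thm:gap}, and reduce the error of its algorithm to $1/6$ by a constant number of repetitions. If $P(x)$ is the resulting acceptance probability, then $p=2P-1$ satisfies \eqref{eq:problem}. By Fact~\ref{f:poly}, its degree is $O(\Phi(n)\sqrt n)$.
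\end{proof}

\end{document}
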